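# Heights of Heegner points and intersections of modular symbols

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Shimura curves and CM-points
2. Hecke operators
3. Orbital integrals
4. Local heights
5. Derivatives of $L$-series
6. Proof of the main theorems

References

## Introduction

This paper gives a short proof of S. Zhang's theorem [Z] on modular abelian varieties of analytic rank at most one, including the exact height formula on which it rests. We state the two results and then describe the argument.

**Main result.** Let $F$ be a totally real field of degree $n$. Let $f$ be a Hilbert newform over $F$ of parallel weight $2$, level $N$ and trivial central character, with Hecke field $\mathbb Q(f)$.

**Theorem A.** *Suppose that $n$ is odd or that $\operatorname{ord}_vN=1$ for some prime $v$. Let $A/F$ be an abelian variety whose $L$-function, away from $N$, is $\prod_\sigma L(s,f^\sigma)$, the product being over the embeddings of $\mathbb Q(f)$. If $\operatorname{ord}_{s=1}L(s,f)\le1$, then*
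$$\operatorname{rank}A(F)=[\mathbb Q(f):\mathbb Q]\operatorname{ord}_{s=1}L(s,f),$$
*and the Shafarevich–Tate group of $A/F$ is finite.*

**Shimura curves and Heegner points.** Let $E/F$ be a totally imaginary quadratic extension with character $\eta$. Let $\Sigma$ be the set of primes dividing $N$ that are inert in $E$. We assume:

(H) $E/F$ is unramified at the primes dividing $2N$, each $v\in\Sigma$ has $\operatorname{ord}_vN=1$, and $n+|\Sigma|$ is odd.

The root numbers of $f$ and $f\otimes\eta$ are then opposite, so $L_E(s,f)=L(s,f)L(s,f\otimes\eta)$ vanishes at $s=1$.

Let $B\supset E$ be a quaternion algebra ramified exactly at $\Sigma$ and at all real places but one. Let $R\supset\mathcal O_E$ be an Eichler order of discriminant $N$. The Shimura curve $X/F$ has complex points
$$B^\times\backslash(\mathbb C-\mathbb R)\times\widehat B^\times/\widehat F^\times\widehat R^\times\ \cup\ \{\text{cusps}\}.$$
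Let $x=[P,1]$, where $P$ is fixed by $E^\times$. Let $z$ be the sum of the distinct conjugates of $x$ over $E$, divided by the order of $(E^\times\cap\widehat F^\times\widehat R^\times)/F^\times$. Its $f$-component $z_f$ lies in $\operatorname{Jac}(X)(E)\otimes\mathbb R$.

**Gross–Zagier formula.** The following is Theorem C of [Z], which extends [GZ].

**Theorem B.** *Under* (H),
$$L_E'(1,f)=\frac{(8\pi^2)^n}{d_F^2\sqrt{d_E}}\,[K_0(1):K_0(N)]\,(f,f)\,\langle z_f,z_f\rangle .$$

Here $d_F$ is the discriminant of $F$, $d_E$ is the norm of the discriminant of $E/F$, and $\langle\ ,\ \rangle$ is the Néron–Tate pairing over $E$. The Petersson norm is taken on $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\mathbb A)$. Its measure gives volume one to each $\mathrm{PGL}_2(\mathcal O_v)$, and at a real place it is $dk\,dx\,dy/y^2$, with $y\in\mathbb R^\times$ and $dk$ of mass one.

**Plan of proof.** We compare the height pairing of two disjoint CM-divisors with a logarithmically weighted intersection of two modular symbols. The symbols are smoothed by forms supported in tubes around them. Their intersection is then both a finite sum of orbital integrals and a sum of two inner products in $L^2$.

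At most places, the comparison is a finite geometric series together with Gross's theorem on canonical liftings. At the real places and at $\Sigma$, we match only the logarithmic singularities. The remaining error is a square-integrable function on a quaternion group, and it has no $f$-component. Finally we apply a sequence of Hecke operators that tends to a projector in $L^2$. This removes the error and leaves two of Hecke's integrals.

The proofs in [Z] and in the more general [YZZ] compare generating series of heights with derivatives of Eisenstein kernels. The present proof needs no such kernel, no holomorphic projection, no resolvent Green function, no self-intersections, no quasi-canonical liftings and no modularity of generating series. As in [Z], we quote the reduction theory of Shimura curves, Kolyvagin's descent and the nonvanishing of quadratic twists. No result of [Z] and no other height formula is used.

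**Earlier work.** The comparison of double cosets is Jacquet's [J]. Its use for heights was proposed by W. Zhang [WZ]. It was carried out over function fields by Yun and W. Zhang [YZ] and by Qiu [Q1], and in higher weight over $\mathbb Q$ by Qiu [Q2]. These are the closest works. I also recall mention of unpublished notes on this approach by Tian, Yuan, S. Zhang and W. Zhang, which I have not seen.

Auxiliary conditions that prevent self-intersection, and error terms on nearby quaternion algebras, come from [YZZ]. The restriction to Hecke operators at split primes follows W. Zhang and Ramakrishnan [R]. Removing Eisenstein terms by a Hecke operator goes back to Manin and Drinfeld, and is also used in [YZ]. Our archimedean forms are compactly supported analogues of the Kudla–Millson forms, which serve as test functions in [MST]. The limiting argument is a version of the linear independence of characters in [JL, §16]. What is added here is the combination of these last two devices, which lets one short argument treat the real places and $\Sigma$ together.

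**Notation.**

- $G=\mathrm{PGL}_2$, $S$ is its diagonal torus, $\mathbf a(t)=\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)$ and $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. We write $G_v=G(F_v)$ and $[G]=G(F)\backslash G(\mathbb A)$, and likewise for other groups.
- $K_v\subset G_v$ is the component of $K_0(N)$. From now on $K_v$ has volume one, so that $\|f\|^2=[K_0(1):K_0(N)](f,f)$.
- $\Pi$ is the representation generated by $f$, and $a_v$ is the eigenvalue on $f$ of the Hecke operator $\mathrm T(v)$. By the root numbers, $\Pi\not\simeq\Pi\otimes\eta$.
- The words split, inert and ramified refer to $E/F$; the last two are used only for finite places. We put $e_v=2$ if $v$ is ramified and $e_v=1$ otherwise. At a finite place, $\varpi$ is a uniformizer and $|\varpi|=q^{-1}$.
- $\Sigma^+$ is the union of $\Sigma$ and the real places. We put $\epsilon_v=-1$ on $\Sigma^+$ and $\epsilon_v=1$ elsewhere, so that $\prod_v\epsilon_v=-1$.

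## 1. Shimura curves and CM-points

In this section we define the CM-divisors and state the geometric facts that we quote.

### 1.1. CM-divisors

Let $H=\widehat B^\times/\widehat F^\times$, and let $T$ be the torus $E^\times/F^\times$. Let $U^0\subset H$ be the image of $\widehat R^\times$, and give each $U^0_v$ volume one. At a split place we identify $(H_v,T_v,U_v^0)$ with $(G_v,S_v,K_v)$.

The group $H$ acts on the tower of Shimura curves $X_U$, and $X=X_{U^0}$. The point $x=[P,1]$ of the tower has stabilizer $T(F)$. By Shimura's reciprocity law, $\operatorname{Gal}(\bar F/E)$ acts on $xH=T(F)\backslash H$ through a surjection onto $T(F)\backslash T(\widehat F)$.

Let $\mathcal S$ be the space of functions
$$\alpha=\alpha_{\rm sp}\otimes\bigotimes_{v\text{ finite, nonsplit}}1_{T_vU_v^0}$$
in $C_c^\infty(T(\widehat F)\backslash H)$, where the factor $\alpha_{\rm sp}$ at the split places is arbitrary. If $U$ fixes $\alpha$, put
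$$Z(\alpha)=\sum_{h\in T(F)\backslash H/U}\frac{\alpha(h)}{|T(F)\cap hUh^{-1}|}\,[xh].$$
This divisor on $X_U$ is rational over $E$. It is compatible with pull-back and with Hecke operators at split places. For $\alpha^0=1_{T(\widehat F)U^0}$ we have $Z(\alpha^0)=z$.

We multiply all pairings on $X_U$ by $\operatorname{vol}(U)$, which makes them independent of $U$. We may therefore shrink $U$ when convenient.

### 1.2. Uniformization and reduction

For a nonsplit place $v$, let $B(v)\supset E$ be the quaternion algebra whose ramification set differs from $\Sigma^+$ exactly at $v$. Write $H'$ for its adjoint group. Let $H^v$ be the part of $H$ away from $v$; thus $H^v=H$ for real $v$. Let $\mathbb C_v$ be a completed algebraic closure of $F_v$, with absolute value extending $|\cdot|_v$.

The following facts are due to Shimura, Doi–Naganuma, Čerednik, Drinfeld and Carayol. See [C], [V], [CV], and [KM] for modular curves.

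**1.2.1. Nonsplit places.** Suppose that $U$ is small away from $v$, and that $U_v=U_v^0$ if $v$ is finite. One can identify $H^v$ with $H'(\widehat F^v)$, compatibly with $T$, so that there is a Hecke-equivariant open embedding
$$H'(F)\backslash M_v\times H^v/U^v\hookrightarrow X_U(\mathbb C_v).$$
The action of $H'(F)$ is free. There is a point $P\in M_v$ with $xh=[P,h]$ for $h\in H^v$. For finite $v$, also $xth=[tP,h]$ for $t\in T_v$. There are two cases.

(a) Let $v\in\Sigma^+$, so that $H'_v=G_v$. Then $M_v$ is $\mathbb P^1(\mathbb C_v)-\mathbb P^1(F_v)$ if $v$ is real, and two copies of this space if $v\in\Sigma$. The image is the complement of the cusps, and the stabilizer of $P$ is $T_v$.

(b) Let $v\notin\Sigma^+$, so that $B(v)_v$ is a division algebra. Then $X_U$ has a smooth model, and $M_v$ is two copies of the Lubin–Tate disc. The discs map isomorphically onto the supersingular residue discs, and $P$ is a canonical lifting.

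At a finite place, the two copies are exchanged by the elements whose reduced norm has odd valuation.

**1.2.2. Split places.** Let $v$ be split. If $xh$ and $xh'$ have the same reduction on the smooth model of level $G(\mathcal O_v)U^v$, then $h$ and $h'$ have the same image in $T(F)\backslash H^v/U^v$.

For any fixed $U_v$, the curves $X_U$ are covered by curves with Drinfeld level structure at $v$. These have regular models, to which the Hecke action away from $v$ extends. For every split $w\ne v$, the group $\mathrm{SL}_2(F_w)$ acts trivially on the irreducible components of their special fibres. It also acts trivially on the geometric components of the generic fibres.

### 1.3. Néron functions

Let $D$ be a divisor on $X_{U,E}$ of degree zero on each geometric component. At a place of $E$ over $v$, it has a Néron function $\lambda_D$ on $X_U(\mathbb C_v)-|D|$, defined up to a constant on each component. We use the following properties [G2].

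- If $t$ is a local parameter at a point where $D$ has multiplicity $c$, then $\lambda_D+c\log|t|$ extends across that point. The extension is harmonic for real $v$ and locally constant for finite $v$.
- The formation of $\lambda_D$ commutes with pull-backs and Hecke operators.
- Suppose that on a regular model the closure of $D$ is orthogonal to all vertical divisors. Then $\lambda_D(D')$ is the intersection number of the closures, times the logarithm of the cardinality of the residue field.
- If $D'$ is disjoint from $D$ and also has degree zero on each component, then
$$\langle D,D'\rangle=-\sum_{\mathfrak v}[E_{\mathfrak v}:F_v]\,\lambda_{D,\mathfrak v}(D'),\tag{1.3.1}$$
where $\mathfrak v$ runs over the places of $E$.

## 2. Hecke operators

In this section we construct the operators that isolate $f$, and a pair of test functions with disjoint CM-divisors. Fix two split primes $\ell\ne\ell'$ not dividing $N$. Enumerate the other split primes not dividing $N$ as $w=w_1,w_2,\dots$.

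### 2.1. Approximating the projector

Since $|a_w|<q_w+1$, we may put
$$\Delta=\left(\frac{\mathrm T(w)^2-(q_w+1)^2}{a_w^2-(q_w+1)^2}\right)^2,\qquad Q_m=\prod_{i\le m}\left(1-\Big(\frac{\mathrm T(w_i)-a_{w_i}}{2q_{w_i}+2}\Big)^2\right)^m.$$
The operator $\Delta$ acts as $1$ on $\Pi$ and on $\Pi\otimes\eta$. It acts as $0$ on any representation of $G_w$ that is trivial on $\mathrm{SL}_2(F_w)$. In particular, $Z(\Delta\alpha)$ has degree zero on each geometric component.

**Lemma 2.1.1.** *Consider the vectors in $L^2([G])$ or $L^2([H'])$ that are spherical at every $w_i$. On this space $Q_m$ converges strongly to the orthogonal projection onto the part belonging to $\Pi$ and $\Pi\otimes\eta$, or to their Jacquet–Langlands transfers.*

*Proof.* The $\mathrm T(w_i)$ are commuting self-adjoint operators of norm at most $q_{w_i}+1$. By the spectral theorem, $Q_m$ tends to the projection onto their joint eigenspace with eigenvalues $a_{w_i}$.

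This eigenspace is orthogonal to the one-dimensional representations. It is also orthogonal to the continuous spectrum, where $\mathrm T(w)$ multiplies by a nonconstant analytic function of the parameter. By [JL], it remains to consider a cuspidal representation $\Pi'$ of $G(\mathbb A)$ that agrees with $\Pi$ at every $w_i$.

Omit finitely many Euler factors and form
$$\frac{L(s,\Pi\times\Pi')\,L(s,\Pi\times\Pi'\otimes\eta)}{L(s,\Pi\times\Pi)\,L(s,\Pi\times\Pi\otimes\eta)}.$$
The split factors cancel. Each inert factor is a product of eight terms $(1-cq^{-2s})^{\pm1}$, with $|c|\le q^{4/9}$ by [KS]. So the quotient is holomorphic and nonzero at $s=1$. The denominator has a pole there [JS], [Sh]. Hence so does the numerator, and $\Pi'$ is $\Pi$ or $\Pi\otimes\eta$. ∎

### 2.2. Regular pairs

Call $\gamma\in G$ *regular* if none of its entries is zero. Call a pair $\alpha,\beta\in C_c^\infty(S_\ell\backslash G_\ell)$ *regular* if $\alpha(\gamma g)\beta(g)\ne0$ implies that $\gamma$ is regular.

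**Lemma 2.2.1.** *Up to a scalar, there is exactly one nonzero equivariant map $p:C_c^\infty(S_\ell\backslash G_\ell)\to\Pi_\ell$. There is a regular pair with $(p\alpha,p\beta)\neq0$, where $(\ ,\ )$ is the invariant bilinear form on $\Pi_\ell$.*

*Proof.* By duality, $p$ corresponds to an embedding of $\Pi_\ell$ in the smooth functions on $S_\ell\backslash G_\ell$. The zeta integral at the centre supplies one.

Let $L$ be the apartment of $S_\ell$ in the tree of $G_\ell$. Under any such embedding, the spherical vector becomes a function on the vertices. Its value $c_i$ depends only on the distance $i$ to $L$, and
$$a_\ell c_0=2c_0+(q-1)c_1,\qquad a_\ell c_i=c_{i-1}+qc_{i+1}\quad(i\ge1).$$
Thus $c_0$ determines the embedding, which proves uniqueness. Moreover
$$q(c_0c_2-c_1^2)=-(c_0-c_1)^2\ne0,$$
because $c_0\ne0$ and $a_\ell\ne q+1$.

Regard Iwahori-invariant functions as functions on oriented edges. Let $\alpha_i$ be the characteristic function of the edges leading from distance $i$ to distance $i+1$. The Iwahori invariants of $\Pi_\ell$ form a plane. This plane contains the two vectors given by evaluating the spherical function at the origin and at the end of an edge. The pairings of $p\alpha_i$ with these vectors form a nonzero multiple of $(c_i,c_{i+1})$. Hence $p\alpha_0$ and $p\alpha_1$ span the plane.

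Let $\beta$ be $\alpha_0$ with its edges reversed. Then $p\beta\ne0$, so $(p\alpha_i,p\beta)\ne0$ for $i=0$ or $1$.

If $\alpha_i(\gamma e)\beta(e)\ne0$, then the edge $e$ separates $\gamma^{-1}L$ from $L$. These apartments therefore have no common end, which says that $\gamma$ is regular. ∎

Let $\mathcal S_0\subset\mathcal S$ consist of the functions whose factor away from $\ell,\ell'$ is that of $\alpha^0$. A pair in $\mathcal S$ is called *regular* if it has a regular pair as a tensor factor at each of $\ell$ and $\ell'$. The operators $\Delta$ and $Q_m$ preserve regularity. Taking $\gamma=1$ shows that the divisors of a regular pair are disjoint.

## 3. Orbital integrals

In this section we choose test functions on $G_v$ at the nonsplit places, and compute their orbital integrals and first derivatives.

### 3.1. Double cosets

Write a quaternion algebra containing $E$ as $E+Ej$, with $jt=\bar tj$. Decompose its elements as $\gamma=\gamma_++\gamma_-$, and put
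$$\xi(\gamma)=-\operatorname{Nrd}(\gamma_-)/\operatorname{Nrd}(\gamma_+).$$
Call $\gamma$ regular if $\xi(\gamma)\ne0,\infty$. A regular element has trivial stabilizer in $T\times T$. By Hilbert's Theorem 90, $\xi$ identifies the regular double cosets with the elements of $j^2\mathrm N(E^\times)$ other than $1$. The same holds locally. By the Hasse norm theorem, the global values are the $\xi\in F-\{0,1\}$ for which $\eta_v(\xi)=-1$ exactly where the algebra ramifies.

For $(G,S)$ the invariant is $\xi=bc/ad$. The regular double cosets again have trivial stabilizers, and are represented by
$$\gamma_\xi=\begin{pmatrix}1&\xi\\1&1\end{pmatrix},\qquad\xi\ne0,1.$$

Let $v$ be finite and nonsplit, and let $\eta_v(\xi)=\epsilon_v$. Choose $\gamma\in H_v$ with invariant $\xi$, and put
$$I_v(\xi)=\int_{H_v}1_{T_vU_v^0}(\gamma h)\,1_{T_vU_v^0}(h)\,dh.$$
For real $v$ and $\xi<0$, put $I_v(\xi)=1$.

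### 3.2. Test functions

At each nonsplit $v$ we define functions $\phi_v,\psi_v$ on $G_v$, compactly supported modulo $S_v$, with
$$\phi_v(\mathbf a(t)g)=\eta_v(t)\phi_v(g),\qquad\psi_v(\mathbf a(t)g)=\psi_v(g).$$

For finite $v$, take $\psi_v=1_{S_vK_v}$. The function $\phi_v$ is right $K_v$-invariant and is supported on one double coset:

- if $v$ is inert, on $S_vK_v$, with $\phi_v(1)=\epsilon_v$;
- if $v$ is ramified, on $S_v\mathbf n(1)\mathbf a(\varpi)K_v$, with $\phi_v(\mathbf n(1)\mathbf a(\varpi))=1$.

The second function is well defined because $v\nmid2$, so that $\eta_v$ is trivial on $1+\varpi\mathcal O_v$.

For real $v$, let $G_v$ act by isometries on the upper half-plane $\mathcal H$, with $g$ acting by $\tau\mapsto g\bar\tau$ if $\det g<0$. Use the coordinates $\tau=y(u+i)$. Choose even smooth functions $\rho_1,\rho_2$ of integral one, supported in $2\le|u|\le3$ and in $|u|\le1$ respectively. The forms $\omega_j=\rho_j(u)\,du$ are smoothings of the geodesic $u=0$. If $\mathbf e$ is the upward unit vector at $i$, put
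$$\phi_v(g)=\omega_1(g\mathbf e),\qquad\psi_v(g)=(*\omega_2)(g\mathbf e).$$
Averaging over directions shows that, on either component of $G_v$, any two $1$-forms satisfy
$$\int\theta_1(g\mathbf e)\,\theta_2(g\mathbf e)\,dg=\frac12\int_{\mathcal H}\theta_1\wedge*\theta_2.\tag{3.2.1}$$

At every place let $y_v$ be the Iwasawa height: $y_v(\mathbf n(x)\mathbf a(t)k)=|t|$ for $k$ in the standard maximal compact subgroup. For nonsplit $v$, define
$$O_v(\xi,s)=\int_{G_v}(\phi_vy_v^s)(\gamma_\xi g)\,(\psi_vy_v^s)(g)\,dg.$$

### 3.3. The local computation

**Proposition 3.3.1.** *If $\eta_v(\xi)=\epsilon_v$, then $O_v(\xi,0)=I_v(\xi)$. If $\eta_v(\xi)=-\epsilon_v$, then $O_v(\xi,0)=0$, and the function $\mu_v(\xi)=O_v'(\xi,0)/(2e_v)$ is as follows.*

1. *For inert $v\notin\Sigma$, it is $-\frac12\log|\varpi\xi|$ if $|\xi|<1$, and $0$ otherwise.*
2. *For ramified $v$, it is $-\frac12\log|\varpi\xi/(1-\xi)|$.*
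3. *For $v\in\Sigma$, it is $-\frac12\log|\xi|$ if $|\xi|<1$, and $0$ otherwise.*
4. *For real $v$, it is smooth for $\xi>0$, vanishes near $1$, and is smooth in $1/\xi$ at infinity. The sum $\mu_v(\xi)+\frac12\log\xi$ extends smoothly to $\xi=0$.*

*Proof.* For finite $v$, put $r=\operatorname{ord}\xi$ and $k=\operatorname{ord}(1-\xi)$. The definition gives
$$O_v(\xi,s)=|1-\xi|^s\,C(s),\qquad C(s)=\sum_{i\in\mathbb Z}\phi_v(\gamma_\xi\mathbf a(\varpi^i))\,q^{-2s\max(i,0)}.$$
Identify the vertex $\mathbf n(x)\mathbf a(t)G(\mathcal O_v)$ with the disc $x+t\mathcal O_v$. Then $\gamma_\xi\mathbf a(\varpi^i)$ gives the disc
$$\xi+\varpi^i(1-\xi)\mathcal O_v\quad(i\ge0),\qquad 1+\varpi^{-i}(1-\xi)\mathcal O_v\quad(i\le0).$$

*Case 1.* The function $\phi_v$ is $\eta_v(t)$ on the disc $t\mathcal O_v$, and vanishes on discs not containing $0$. Hence $C=0$ if $k>0$. Otherwise
$$C(s)=\sum_{i=0}^r(-1)^iq^{-2is}\quad(r\ge0),\qquad C(s)=\sum_{i=0}^{-r}(-1)^i\quad(r<0).$$
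For odd $r$, this gives $C(0)=0$ and the stated derivative. For even $r$, it gives $C(0)=1$ when $k\le0$.

On the other side $T_v\subset U_v^0$, and the maximal order is $\mathcal O_{E,v}+\mathcal O_{E,v}j$ with $j^2=1$. So $I_v(\xi)=1_{U_v^0}(\gamma)$, which is $1$ exactly when $k\le0$.

*Case 2.* The function $\phi_v$ is $\eta_v(x)$ on the disc $x(1+\varpi\mathcal O_v)$, and vanishes on all other discs. Hence
$$C(s)=\begin{cases}1+\eta_v(\xi)\,|\varpi\xi/(1-\xi)|^{2s}&k\le0,\\1&k=1,\\0&k\ge2.\end{cases}$$
If $\eta_v(\xi)=-1$, then $k\le0$ and the assertion follows.

If $\eta_v(\xi)=1$, write $B_v=\operatorname{End}_{F_v}(E_v)$, with $j$ the conjugation. We may take $\gamma=1+bj$ with $\mathrm N(b)=\xi$. Let $e$ be the edge joining the lattices $\mathcal O_{E,v}$ and $\varpi_E\mathcal O_{E,v}$. Then $I_v(\xi)$ is the number of vertices common to $e$ and $\gamma e$.

If $k\le0$, one of $\gamma$ and $b^{-1}\gamma$ preserves both lattices and has unit determinant. So $I_v=2$. If $k>0$, we may take $b\in1+\varpi\mathcal O_v$ and $\bar\varpi_E=-\varpi_E$. In the basis $1,\varpi_E$ we then have $\gamma=\operatorname{diag}(1+b,1-b)$. This translates an apartment through $e$ by $k$ steps. So $I_v=1$ for $k=1$, and $I_v=0$ for $k\ge2$.

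*Case 3.* The matrix $\gamma_\xi\mathbf a(\varpi^i)$ lies in $S_vK_v$ exactly when $1\le i\le r$. Thus
$$C(s)=\sum_{1\le i\le r}(-1)^{i-1}q^{-2is}.$$
For even $r$, this gives $C(0)=0$ and the stated derivative. For odd $r$, $C(0)$ is $1$ if $r>0$ and $0$ otherwise. The same is true of $I_v(\xi)=1_{U_v^0}(\gamma)$, because $r>0$ says that $\operatorname{Nrd}\gamma$ has even valuation.

*Case 4.* The $u$-coordinate of $\gamma_\xi\tau$, and the product of the imaginary parts of $\tau$ and $\gamma_\xi\tau$, are
$$u'=\frac{(1+u^2)y+(1+\xi)u+\xi/y}{|1-\xi|},\qquad Y=\frac{|1-\xi|}{|u+i+1/y|^2}.$$
By (3.2.1),
$$O_v(\xi,s)=\int_{\mathcal H}Y^s\,\omega_2\wedge\gamma_\xi^*\omega_1=\int\rho_2(u)\int_0^\infty Y^s\rho_1(u')\,\frac{\partial u'}{\partial y}\,dy\,du .$$
This is smooth for $\xi\neq0$ and vanishes near $\xi=1$. If $\xi<0$, then $u'$ increases from $-\infty$ to $+\infty$, so $O_v(\xi,0)=1$. If $\xi>0$, then $u'$ tends to $+\infty$ at both ends, so $O_v(\xi,0)=0$.

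Let $\xi>0$ be near $0$ or $\infty$, and fix $u,u'$ in the supports of $\rho_2,\rho_1$. The quadratic equation for $y$ has no positive root if $u'<0$. It has two simple positive roots $y_-<y_+$ if $u'>0$. Therefore
$$\mu_v(\xi)=\iint_{u'>0}\rho_2(u)\rho_1(u')\log\frac{|u+i+1/y_-|}{|u+i+1/y_+|}\,du\,du'.$$
Near $\xi=0$, the functions $y_+$ and $y_-/\xi$ are smooth and positive. So the logarithm is $-\log\xi$ plus a smooth function, and it is integrated against a measure of mass $\frac12$. Near $\xi=\infty$, both $y_-$ and $y_+/\xi$ are smooth positive functions of $1/\xi$, so the logarithm is smooth. ∎

### 3.4. The global sum

For a regular pair $\alpha,\beta\in\mathcal S$, define functions on $G(\mathbb A)$ by
$$\Phi=\alpha_{\rm sp}\otimes\bigotimes_v\phi_v,\qquad\Psi=\beta_{\rm sp}\otimes\bigotimes_v\psi_v.$$
Put $I_{\rm sp}(\xi)=\int\alpha_{\rm sp}(\gamma_\xi g)\beta_{\rm sp}(g)\,dg$ and
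$$J(\alpha,\beta)=\frac{d}{ds}\Big|_{s=0}\ \sum_{\xi\in F-\{0,1\}}I_{\rm sp}(\xi)\prod_{v\text{ nonsplit}}O_v(\xi,s).$$
The sum is finite. Indeed, $1/(1-\xi)=ad/(ad-bc)$ is an $S\times S$-invariant regular function on $G$, so the supports confine it to a compact subset of $\mathbb A$. In each product almost all factors equal $1$.

Since $\prod\eta_v(\xi)=1$ and $\prod\epsilon_v=-1$, each product has a factor that vanishes at $s=0$. Leibniz's rule gives $J=\sum_vJ_v$, where $J_v$ has the derivative at $v$. A nonzero term of $J_v$ has $\eta_{v'}(\xi)=\epsilon_{v'}$ for all $v'\ne v$, so its $\xi$ comes from $B(v)$. By Proposition 3.3.1,
$$J_v(\alpha,\beta)=2e_v\sum_{\gamma\in T(F)\backslash H'(F)/T(F)}\mu_v(\xi(\gamma))\int_{H^v}\alpha^v(\gamma h)\,\beta^v(h)\,dh,\tag{3.4.1}$$
where the sum is over the regular double cosets.

## 4. Local heights

In this section we compare the height pairing with $J$, place by place. Fix a regular pair $\alpha,\beta\in\mathcal S_0$, and put
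$$\alpha_m=Q_m\Delta\alpha,\qquad\beta_0=\Delta\beta,$$
with $Q_0=1$. At a given place of $E$, let $\lambda_m$ be a Néron function of $Z(\alpha_m)$. Put $\Lambda_v(m)=\operatorname{vol}(U)\,\lambda_m(Z(\beta_0))$.

### 4.1. Split places

**Proposition 4.1.1.** *At both places over a split $v$, we have $\Lambda_v(m)=0$.*

*Proof.* One of $\ell,\ell'$ differs from $v$. Regularity at that prime and 1.2.2 show that the closures of the two divisors are disjoint.

It remains to check that the closure of $Z(\alpha_m)$ is orthogonal to the vertical divisors. If $v\nmid N\ell\ell'$, the model is smooth, and this follows from the vanishing of the degrees. Otherwise $v\ne w$, and we pass to the regular models of 1.2.2. Intersection with a fixed vertical divisor is an $\mathrm{SL}_2(F_w)$-invariant functional of the test function. It therefore vanishes on $\alpha_m=\Delta(Q_m\alpha)$. ∎

### 4.2. Nonsplit places

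**Proposition 4.2.1.** *Let $v$ be nonsplit. The difference $2\Lambda_v(m)-J_v(\alpha_m,\beta_0)$ is zero if $v\notin\Sigma^+$. It tends to zero as $m\to\infty$ if $v\in\Sigma^+$.*

*Proof.* Regard $\lambda_m$ as a function on $H'(F)\backslash(H'_v\times H^v)$ through the map $(g,h)\mapsto[gP,h]$. For a function $k$ on this space, put
$$\mathcal E(k)=e_v\int_{T(F)\backslash(T_v\times H^v)}\beta_0^v(h)\,k(t,h)\,dt\,dh,$$
where $T_v$ has volume one. The integral is over a compact set. For finite $v$ the set $T_vU_v^0$ has volume $e_v$, so 1.2.1 gives $\Lambda_v(m)=\mathcal E(\lambda_m)$.

We compare $\lambda_m$ with
$$\mathcal G_m(g,h)=\sum_{\gamma\in T(F)\backslash H'(F)}\mu_v(\xi(\gamma g))\,\alpha_m^v(\gamma h),$$
where $\mu_v$ is extended to $\xi=\infty$ by continuity. The function $\mu_v\circ\xi$ has compact support in $H'_v$. So the sum is locally finite, and $\mathcal G_m$ has compact support. By regularity, only regular $\gamma$ contribute to $\mathcal E(\mathcal G_m)$. Unfolding and (3.4.1) give
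$$2\mathcal E(\mathcal G_m)=J_v(\alpha_m,\beta_0).$$

*The case $v\notin\Sigma^+$.* Let $d$ be the distance in a Lubin–Tate disc, and let $d=1$ for points in different discs. Intersection on the smooth model gives
$$\lambda_m(g,h)=-\sum_{\gamma\in T(F)\backslash H'(F)}\alpha_m^v(\gamma h)\sum_{P'\in T_vP}\log d(\gamma gP,P').$$

Let $\mathcal D$ be the maximal order of $B(v)_v$. By [G1, Proposition 3.3], the canonical lifting modulo $\varpi_E^i$ has endomorphism ring $\mathcal O_{E,v}+\varpi_E^{i-1}\mathcal D$. We have $\mathcal D=\mathcal O_{E,v}+\mathcal O_{E,v}j$, where $j^2$ is a uniformizer for inert $v$ and a unit for ramified $v$. In both cases the theorem says that
$$d(gP,P)^2=|\varpi\operatorname{Nrd}(g_-)|=|\varpi\xi(g)/(1-\xi(g))|\qquad(g\in\mathcal D^\times).$$

For inert $v$, we have $T_vP=\{P\}$, and $gP$ lies in the disc of $P$ exactly when $|\xi(g)|<1$. For ramified $v$, the set $T_vP$ has one point in each disc, and $H'_v=T_v\mathcal D^\times$. So in both cases Proposition 3.3.1 gives $\lambda_m=\mathcal G_m$.

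*The case $v\in\Sigma^+$.* Diagonalize $E_v$ over $\mathbb C_v$, so that $B(v)_v$ consists of the matrices $\left(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\right)$ and $P$ has coordinate $t=0$. Then
$$|t(gP)|^2=|b/\bar a|^2=|\xi(g)|.$$
By Proposition 3.3.1, the only singularity of $\mu_v(\xi(g))$ is $-\log|t(gP)|$ along $T_v$. Thus $\lambda_0$ and $\mathcal G_0$ have the same singularities. Their difference $k=\lambda_0-\mathcal G_0$ extends to a smooth function on $[H']$, invariant under $T_v$ on the right. It is bounded, since $\lambda_0$ is harmonic at any cusps. We may take $\lambda_m=Q_m\lambda_0$, and then $\lambda_m-\mathcal G_m=Q_mk$.

Neither $\Pi_v$ nor $\Pi_v\otimes\eta_v$ has a $T_v$-fixed vector. For real $v$, they are discrete series of weight two. For $v\in\Sigma$, they are unramified quadratic twists of $C^\infty(\mathbb P^1(F_v))/\mathbb C$; the twists are trivial on $T_v$, and $T_v$ is transitive on $\mathbb P^1(F_v)$. Lemma 2.1.1 therefore gives $Q_mk\to0$ in $L^2$.

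For $v\in\Sigma$, the functions $Q_mk$ lie in a fixed finite-dimensional space, so they tend to zero uniformly. For real $v$, the Laplacian of $k$ is smooth and compactly supported, so the same argument applies to it. Thus $Q_mk$ and its Laplacian both tend to zero in $L^2$. The interior elliptic estimate on a surface gives $Q_mk\to0$ uniformly on compact sets. In either case $\mathcal E(Q_mk)\to0$. ∎

The set $\Sigma^+$ is finite, and $[E_v:F_v]=2$ at every nonsplit place. So (1.3.1) gives:

**Corollary 4.2.2.** *As $m\to\infty$,*
$$\langle Z(\alpha_m),Z(\beta_0)\rangle+J(\alpha_m,\beta_0)\longrightarrow0.$$

## 5. Derivatives of $L$-series

In this section we express $J$ through inner products in $L^2([G])$ and compute its limit.

### 5.1. Poincaré series

For $\alpha,\beta\in\mathcal S_0$, define $\Phi,\Psi$ as in 3.4, and let $y=\prod_vy_v$. These three functions are left $S(F)$-invariant. If $\Xi$ is such a function, compactly supported modulo $S(\mathbb A)$, then the sum
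$$\Theta(\Xi)(g)=\sum_{\gamma\in S(F)\backslash G(F)}\Xi(\gamma g)$$
is locally finite.

**Lemma 5.1.1.** *If $\Xi$ is one of $\Phi$, $\Psi$, $\Phi\log y$, $\Psi\log y$, then $\Delta\Theta(\Xi)$ is bounded.*

*Proof.* By reduction theory it suffices to consider $g=\mathbf a(t)g_0$. Here $g_0$ lies in a fixed compact set, and $t$ is a large real number placed at all real places.

If $\Xi(\gamma g)\ne0$, then $\mathbf a(t)^{-1}\gamma^{-1}\operatorname{diag}(1,-1)\gamma\,\mathbf a(t)$ lies in a fixed compact set of adelic matrices. Its lower left entry is $t$ times the element $-2ac/(ad-bc)$ of $F$. For large $t$ this forces $ac=0$. Hence
$$\Theta(\Xi)(g)=\sum_\delta\sum_{x\in F}\Xi(\delta\mathbf n(x)g),$$
where $\delta$ runs over the two elements of the Weyl group.

As a function of $x$, the summand is $h_0(x/t)+h_1(x/t)\log t$, with $h_0,h_1$ in a bounded subset of $C_c^\infty(\mathbb A)$. Poisson summation gives $\Theta(\Xi)=\Theta_0+O(1)$, where
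$$\Theta_0(g)=\sum_\delta\int_{\mathbb A}\Xi(\delta\mathbf n(x)g)\,dx$$
and $dx$ is self-dual.

The function $\Theta_0$ is left invariant under $\mathbf n(\mathbb A)$. For $t\in F_w^\times$, the value $\Theta_0(\mathbf a(t)g)$ has the form $|t|(c_0+c_1\log|t|)$. So $(\mathrm T(w)-q_w-1)^2$ annihilates $\Theta_0$, and hence so does $\Delta$. Applying $\Delta$ to the error term only enlarges the compact set of $g_0$. ∎

For any $\alpha,\beta\in\mathcal S_0$, put
$$\mathcal L(\alpha,\beta)=\frac d{ds}\Big|_{s=0}\sum_\varphi\Big(\int_{[G]}\Theta(\Phi y^s)\,\varphi\Big)\Big(\int_{[G]}\Theta(\Psi y^s)\,\bar\varphi\Big),$$
where $\varphi$ runs over an orthonormal basis of $\Pi\oplus(\Pi\otimes\eta)$. The integrals are entire in $s$, because cusp forms decrease rapidly along $S$. Only a finite-dimensional space contributes, since the level is fixed and the test functions have weights $\pm2$ at each real place.

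**Proposition 5.1.2.** *For a regular pair, $J(\alpha_m,\beta_0)\to\mathcal L(\alpha,\beta)$.*

*Proof.* Consider
$$\int_{[G]}Q_m\Delta\Theta(\Phi y^s)\cdot\Delta\Theta(\Psi y^s).$$
Group the terms of the product by double cosets in $S(F)\backslash G(F)/S(F)$. Only finitely many occur, and all are regular. For regular $\gamma$, the map $g\mapsto(S\gamma g,Sg)$ is a closed immersion. So the integrand has compact support, independent of $s$, and we may unfold and differentiate.

The result is $\sum_\xi I_{\rm sp}(\xi,s)\prod_vO_v(\xi,s)$, where $I_{\rm sp}(\xi,0)$ is the integral of 3.4 for $\alpha_m,\beta_0$. Each product vanishes at $s=0$. The derivative is therefore $J(\alpha_m,\beta_0)$, that is,
$$J(\alpha_m,\beta_0)=\int_{[G]}Q_m\Delta\Theta(\Phi\log y)\cdot\Delta\Theta(\Psi)+\int_{[G]}Q_m\Delta\Theta(\Phi)\cdot\Delta\Theta(\Psi\log y).$$
The four functions $\Delta\Theta$ are in $L^2$ by Lemma 5.1.1. Now apply Lemma 2.1.1, and recall that $\Delta$ acts as $1$ on $\Pi$ and $\Pi\otimes\eta$. ∎

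### 5.2. Hecke's integrals

If $\varphi$ has Whittaker function $\prod W_v$, then for large $\operatorname{Re}s$,
$$\int_{[G]}\Theta(\Phi y^s)\,\varphi=\prod_v\int_{G_v}\Phi_v\,y_v^s\,W_v,$$
and likewise for $\Psi$. Each local integral converges absolutely near $s=0$. Almost all of them are Euler factors of $L(1+s,f)$ or of $L(1+s,f\otimes\eta)$.

In each term of $\mathcal L$, the product of the two $L$-functions vanishes at $s=0$. So the local integrals at $\ell,\ell'$ enter only through their values at $s=0$, and these are invariant pairings with $\Pi_\ell$ and $\Pi_{\ell'}$. Write $p$ also for the tensor product of the maps of Lemma 2.2.1 at $\ell$ and $\ell'$. By uniqueness, there is a constant $c_{\mathcal L}$ with
$$\mathcal L(\alpha,\beta)=c_{\mathcal L}\,(p\alpha,p\beta)\qquad(\alpha,\beta\in\mathcal S_0).\tag{5.2.1}$$

**Proposition 5.2.1.** *The contribution of $\Pi$ to $\mathcal L(\alpha^0,\alpha^0)$ is*
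$$-\frac{d_F^2\sqrt{d_E}}{(8\pi^2)^n\|f\|^2}\,L_E'(1,f).$$

*Proof.* The relevant space has as orthogonal basis the $2^n$ translates of $f$ by $\mathbf a(\pm1)$ at the real places. These elements fix $\mathbf e$, so all the translates contribute equally.

Use the standard additive character $\chi$ of $\mathbb A/F$, which is $e^{2\pi ix}$ at the real places. At a finite place let $\delta$ be the valuation of the different. Then $W_v(\mathbf a(\varpi^i))=q^{-i}a(v^{i+\delta})$, where $a(\cdot)$ denotes the Fourier coefficients of $f$. Summing over $i$, the local integral of $\Psi$ is $q^{\delta(1+s)}L_v(1+s,f)$. At a split or inert place, that of $\Phi$ is
$$\epsilon_v\,\eta_v(\varpi^\delta)\,q^{\delta(1+s)}L_v(1+s,f\otimes\eta).$$
At a ramified place we sum over the discs $\varpi^{i-1}u+\varpi^i\mathcal O_v$, with $u$ a unit modulo $\varpi$. Only $i=-\delta$ contributes, and we get
$$q^{\delta(1+s)}\sum_u\eta_v(\varpi^{-\delta-1}u)\,\chi_v(\varpi^{-\delta-1}u).$$

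The number $\eta_v(\varpi^\delta)$ in the first case, and the Gauss sum divided by $\sqrt q$ in the second, are the local root numbers of $\eta$. The global root number of $\eta$ is $1$, and each real one is $i$. So the product of the finite ones is $i^{-n}$. The finite places together contribute
$$(-1)^{|\Sigma|}\,i^{-n}\,d_F^{2+2s}\sqrt{d_E}\,L_E(1+s,f).$$

At a real place put $\Omega=e^{2\pi i\tau}d\tau$. Then $W_v(g)=-i\,\Omega(g\mathbf e)$ on the identity component, and $W_v=0$ on the other. Integrating along the rays where $u$ is constant gives $\int\omega_j\wedge\Omega=i/2\pi$. Since $*\Omega=-i\Omega$, formula (3.2.1) gives
$$\int\phi_vW_v=-\frac i{4\pi},\qquad\int\psi_v\overline{W}_v=\frac1{4\pi}.$$
With the factor $2$ from the basis, each real place contributes $-i/(8\pi^2)$. The total sign is $(-1)^{|\Sigma|}i^{-n}(-i)^n=(-1)^{n+|\Sigma|}=-1$. ∎

## 6. Proof of the main theorems

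### 6.1. Proof of Theorem B

The Hecke operators act on $\operatorname{Jac}(X_U)(E)\otimes\mathbb R$ through $\operatorname{End}(\operatorname{Jac}X_U)\otimes\mathbb R$, which acts faithfully on the holomorphic differentials. By Lemma 2.1.1, the class of $Z(Q_m\Delta\alpha)$ therefore tends to the component $Z(\alpha)^*$ of $Z(\alpha)$ belonging to $\Pi$ and $\Pi\otimes\eta$.

These two representations agree at $\ell$ and $\ell'$. So $\alpha\mapsto Z(\alpha)^*$ maps $\mathcal S_0$ equivariantly into a sum of copies of $\Pi_\ell\otimes\Pi_{\ell'}$. By Lemma 2.2.1 it factors through $p$. The height pairing is invariant, so for some constant $c$,
$$\langle Z(\alpha)^*,Z(\beta)^*\rangle=c\,(p\alpha,p\beta)\qquad(\alpha,\beta\in\mathcal S_0).$$

Choose a regular pair with $(p\alpha,p\beta)\ne0$. Corollary 4.2.2, Proposition 5.1.2 and (5.2.1) give $c=-c_{\mathcal L}$. Now take $\alpha=\beta=\alpha^0$:
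$$\langle z^*,z^*\rangle=-\mathcal L(\alpha^0,\alpha^0).$$

If some prime ramifies in $E$, then $\Pi\otimes\eta$ has no vector of level $N$ and contributes to neither side. Theorem B follows from Proposition 5.2.1.

If no prime ramifies, then $f\otimes\eta$ is a newform of level $N$ with the same norm and the same $L_E$. The right side is then twice the contribution of $\Pi$. For the left side, $\eta\circ\operatorname{Nrd}$ defines a sign on the components of $X_E$, equal to $1$ on those that meet $z$. Multiplication by this sign is an isometry that fixes $z$ and exchanges the two eigenspaces. So the left side is $2\langle z_f,z_f\rangle$, and Theorem B follows again. ∎

### 6.2. Proof of Theorem A

We quote two results.

**Nonvanishing of twists** [FH, Theorem B]. Consider the quadratic characters with prescribed components at finitely many places. If the corresponding twists of $f$ all have root number $+1$, then infinitely many of them have nonzero central value. If they all have root number $-1$, then infinitely many have nonzero central derivative.

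**Kolyvagin's descent** [KL], [N, Theorem 3.2]. Let $A$ be the quotient of $\operatorname{Jac}(X)$ attached to $f$, and suppose that $\Pi\not\simeq\Pi\otimes\eta$. If the component of $z$ in $A(E)\otimes\mathbb Q$ is nonzero, then it spans this space over $\mathbb Q(f)$, and the Shafarevich–Tate group of $A/E$ is finite.

Take $\Sigma=\emptyset$ if $n$ is odd. If $n$ is even, let $\Sigma$ consist of one prime exactly dividing $N$. Require $E$ to be totally imaginary, inert at $\Sigma$, and split at the other primes dividing $2N$. Then (H) holds. By the first result we can choose $E$ so that $L_E(s,f)$ has a simple zero at $s=1$. Theorem B gives $z_f\ne0$.

Since $R$ is an Eichler order, the Jacquet–Langlands correspondence and classical newform theory show that $f$ occurs once in the differentials of $X$. The Eichler–Shimura relation [C] then gives a quotient of $\operatorname{Jac}(X)$ with multiplication by $\mathbb Q(f)$ and the required $L$-function. By Faltings's theorem it is isogenous to $A$. Both assertions of Theorem A are invariant under isogeny, so we take $A$ to be this quotient.

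By the second result, $A(E)\otimes\mathbb Q$ is a line over $\mathbb Q(f)$, and the Shafarevich–Tate group of $A/E$ is finite. That of $A/F$ is then finite too, because the kernel of restriction lies in the finite group $H^1(\operatorname{Gal}(E/F),A(E))$.

It remains to find the action of $\operatorname{Gal}(E/F)$ on this line. Complex conjugation sends $[P,h]$ to $[\bar P,h]=[P,j^{-1}h]$, where $B=E+Ej$ [MS]. Let $\mathbf w\in H$ be the product of the Atkin–Lehner elements at the primes dividing $N$. The coset $T_vj$ meets $U_v^0$ for $v\nmid N$, and meets $\mathbf w_vU_v^0$ for $v\mid N$. Hence $\bar z=\mathbf wz$.

On the newvector, $\mathbf w_v$ acts by the root number $\varepsilon(\Pi_v)$ if $v$ is split, and by $-\varepsilon(\Pi_v)$ if $v\in\Sigma$. Each real root number is $-1$. So conjugation acts on $A(E)\otimes\mathbb Q$ by
$$(-1)^{n+|\Sigma|}\varepsilon(\Pi)=-\varepsilon(\Pi).$$
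This is $+1$ if $L(s,f)$ has a simple zero at $s=1$, and $-1$ if $L(1,f)\ne0$. The rank of $A(F)$ is accordingly $[\mathbb Q(f):\mathbb Q]$ or $0$. ∎
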